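\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Anisotropic mean curvature flows with no limit shape]{Convex solutions to anisotropic mean curvature flow with no limit shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Huisken's theorem on convex hypersurfaces fails for anisotropic mean curvature flow in $\R^{n+1}$ for every $n \geq 2$. For suitable smooth integrands close to area, there is an open set of convex bodies that shrink to points and have no self-similar blow-up. We also construct closed mean convex shrinkers that are not convex, so the Huisken-Sinestrari convexity estimate fails as well.
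\end{abstract}
\maketitle

\section{Introduction}
Huisken \cite{H1} proved that mean curvature flow shrinks every closed convex hypersurface to a round point. His monotonicity formula \cite{H2} implies that tangent flows are self-similar. If the initial hypersurface is only mean convex, then blow-ups are still convex, by work of Huisken-Sinestrari \cite{HS} and White \cite{W}.

Here we ask what remains of these results when area is replaced by the energy $\int_{\Sigma} \Phi(\nu)$ of a hypersurface $\Sigma \subset \R^{n+1}$ with outer unit normal $\nu$. By an integrand we mean a positive function $\Phi \in C^{\infty}(\Sp^n)$ whose one-homogeneous extension has uniformly convex level sets. The anisotropic mean curvature is $H_{\Phi} := \text{div}_{\Sigma}\,D\Phi(\nu)$, and anisotropic mean curvature flow moves $\Sigma$ with normal velocity
\begin{equation}\label{Flow}
V = -M(\nu)\,H_{\Phi}.
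\end{equation}
We consider the two usual choices of the mobility $M$. The choice $M = 1$ gives the $L^2$ gradient flow of the energy. The choice $M = \Phi$ gives the mean curvature flow of a normed space \cite{BP}, under which the Wulff shape (the convex body with support function $\Phi$) shrinks homothetically. These flows model the motion of crystal surfaces; see \cite{Gi}, and \cite{ADMS} for recent work on weak solutions.

The case of convex curves is well understood. They shrink to points and their blow-ups are self-similar, and if $M = \Phi$ is even then the limit is the Wulff shape (Gage \cite{Ga}, Gage-Li \cite{GL}, Chou-Zhu \cite{CZ}). In all dimensions, Andrews \cite{A} proved that convex hypersurfaces converge to the Wulff shape under the volume-preserving flow. In the other direction, Paolini-Pasquarelli \cite{PP} and Novaga-Paolini \cite{NP} found that the Wulff shape can be unstable for crystalline (hence non-smooth) energies in $\R^3$. To our knowledge it has remained open, for every $n \geq 2$, whether convex solutions to (\ref{Flow}) are asymptotically self-similar, and whether mean convex solutions are asymptotically convex.

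We show that both answers are negative. Suppose that a solution $K_t$ shrinks to a point $z_*$ at time $t_*$. A blow-up is a limit of $\lambda_i^{-1}(K_{t_* + \lambda_i^2t} - z_*)$ with $\lambda_i \rightarrow 0$, in Hausdorff distance and locally uniformly in $t < 0$. Two sets are homothetic if they differ by a translation and a dilation.

\begin{thm}\label{Main}
Let $n \geq 2$ and $\alpha \in (0,1)$. There exist even integrands $\Phi$, arbitrarily close to $1$ in $C^{2,\alpha}(\Sp^n)$, with the following property. There is a nonempty Hausdorff-open set of convex bodies such that, for either mobility, the flow $K_t$ of any smooth body in this set shrinks to a point at a time $t_*$, and:
\begin{enumerate}
\item the inradius and the diameter of $K_t$ are comparable to $\sqrt{t_* - t}$;
\item no homothetic copies of $K_t$ converge as $t \rightarrow t_*$ to a convex body with nonempty interior;
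\item every blow-up has two time slices that are not homothetic.
\end{enumerate}
The same holds for all integrands in a $C^2$ neighborhood of $\Phi$.
\end{thm}

\noindent By the results on curves, Theorem \ref{Main} decides the question of asymptotic self-similarity in every dimension. The failure survives perturbations of both the initial body and the integrand, and it occurs for analytic integrands. It also excludes an analogue of the monotonicity formula (see Remark \ref{Monotonicity}). Our second result concerns mean convex flows.

\begin{thm}\label{Dumbbell}
Let $n \geq 2$. There exist an even integrand $\Phi$ and a smooth embedded sphere $\Sigma \subset \R^{n+1}$ such that $H_{\Phi} > 0$ on $\Sigma$, the family $\sqrt{-t}\,\Sigma$ solves (\ref{Flow}) with $M = \Phi$, and $\Sigma$ has a negative principal curvature at some point.
\end{thm}

\noindent Thus the least principal curvature of a closed mean convex solution need not be bounded below by $-\eta H_{\Phi} - C(\eta)$ for small $\eta > 0$.

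The method comes from Mooney's construction of entire anisotropic minimal graphs \cite{Mo}, where the solution is chosen first and the equation is read as a linear condition on the integrand. For Theorem \ref{Main} we choose a long cigar whose axis precesses forever. We cannot prescribe this motion exactly, because the same normal directions are visited at all times. However, near a shrinking cylinder only the elongation and the tilt of the cigar matter. These follow a vector field that is linear in the fine structure of $\Phi$, and we solve for the fine structure that gives this field an attracting cycle. The analysis of the neutral modes of a cylinder is familiar from Filippas-Kohn \cite{FK} and Angenent-Daskalopoulos-\v{S}e\v{s}um \cite{ADS}. Prescribing the dynamics of neutral modes through the choice of equation is an idea used by Pol\'{a}\v{c}ik \cite{Po} for semilinear problems. For Theorem \ref{Dumbbell} we choose a dumbbell made of cones, find its Wulff shape from a linear ODE, and then smooth both.

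\section{Preliminaries}\label{Preliminaries}

\subsection{Convex Solutions}
We extend $\Phi$ and $M$ to be one-homogeneous. The boundaries of the sets $K_t = \{w(\cdot,t) \leq 0\}$ solve (\ref{Flow}) if
\begin{equation}\label{LevelSet}
w_t = M(Dw)\tr\left(D^2\Phi(Dw)\,D^2w\right) \quad \text{on } \{w = 0\}.
\end{equation}
The flow commutes with translations and parabolic dilations, and obeys the comparison principle. A smooth convex body has a unique smooth evolution for a short time, and it remains convex (see \cite{GGIS}, \cite{A}). In particular the bodies $K_t$ are nested. The smooth evolution continues as long as $K_t$ contains a fixed ball. Indeed, by convexity $\partial K_t$ is then locally a graph with bounded gradient. Such a graph solves a uniformly parabolic quasilinear equation, and interior estimates \cite{L} bound all of its derivatives.

\subsection{Graphs over a Cylinder}
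We denote points in $\R^n \times \R$ by $(x,y)$ and normal vectors by $(\xi,p)$. We let $\theta \in \Sp^{n-1}$, write $\langle \cdot \rangle$ for the average over $\Sp^{n-1}$, and set
$$\rho := \sqrt{2(n-1)}, \qquad \A := \rho^{-2}\Delta_{\Sp^{n-1}}.$$
The eigenvalues of $-\A$ on spherical harmonics of degrees $0,\,1,\,2$ are $0,\,\frac{1}{2},\,\frac{n}{n-1}$.

Fix $\beta \in (\alpha,1)$, and an even function $g \in C^{\infty}_c(\R)$ with $g(s) = s^2/2$ for $|s| \leq 1$. For $\eps > 0$ small let
$$\delta := \eps^{\beta}, \qquad \ell := (\log \eps)^2.$$
Our integrands are
\begin{equation}\label{PhiDef}
\Phi_{\eps} := \sqrt{|\xi|^2 + p^2} + |\xi|\,\kappa\left(\frac{\xi}{|\xi|}\right) g\left(\frac{p}{|\xi|}\right) + \delta\rho^2\eps^2\,|\xi|\,G\left(\frac{\xi}{|\xi|},\,\frac{p}{\rho\eps|\xi|}\right).
\end{equation}
Here $\kappa \in C^{\infty}(\Sp^{n-1})$ is even and small in $C^3$, and $G(\theta,s) \in C^{\infty}_c(\Sp^{n-1} \times \R)$ is even in each variable. They will be chosen in Section \ref{Proof}. The last term in (\ref{PhiDef}) is $O(\eps^{\beta - \alpha})$ in $C^{2,\alpha}(\Sp^n)$. Hence $\Phi_{\eps}$ is an even integrand, and it is as close to $1$ as we like when $\kappa$ and $\eps$ are small. We write
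$$k := 1 + \kappa \in [1/2,\,2], \qquad d := G_{ss}.$$

In this section and the next, $\Phi$ is any integrand with $\|\Phi - \Phi_{\eps}\|_{C^2(\Sp^n)} \leq \eps^2$. For $1/2 \leq |\xi| \leq 2$ and $|p| \leq 1/2$, differentiating (\ref{PhiDef}) gives
\begin{equation}\label{PhiEst}
\begin{gathered}
\bigl|M - |\xi|\bigr| + \bigl|D^2_{\xi\xi}\Phi - D^2|\xi|\bigr| \leq C(p^2 + \eps^2), \qquad |D^2_{\xi p}\Phi| \leq C(|p| + \eps), \\
|\xi|\,\Phi_{pp} = k\left(\frac{\xi}{|\xi|}\right) + \delta\,d\left(\frac{\xi}{|\xi|},\,\frac{p}{\rho\eps|\xi|}\right) + O(p^2 + \eps^2).
\end{gathered}
\end{equation}

Given a solution $K_t$, suppose that the rescaled body $e^{\tau/2}K_{1-e^{-\tau}}$ is described in some region by $|x| \leq R := \rho(1 + u(x/|x|,y,\tau))$. With $w = |x| - R$, equation (\ref{LevelSet}) becomes
$$R_{\tau} = -M(Dw)\tr\left(D^2\Phi(Dw)D^2w\right) + \tfrac{1}{2}(R - yR_y).$$
On the hypersurface we have $Dw = \left(\theta - \frac{\nabla_{\theta}u}{1+u},\,-\rho u_y\right)$, $w_{yy} = -\rho u_{yy}$, and $D_xw_y = -\frac{\nabla_{\theta}u_y}{1+u}$. The contraction of $D^2|\xi|$ with $D_x^2w$ is the mean curvature of a slice $\{y = \text{const}\}$, whose linear approximation is $\rho^{-1}\left((n-1)(1-u) - \Delta_{\Sp^{n-1}}u\right)$. Let $\nabla$ denote the derivative in $(\theta,y)$, and let $|u|_1 := |u| + |\nabla u|$. Using (\ref{PhiEst}) and the boundedness of $\nabla_{\theta}d$ and $s\,d_s$, we find that wherever $|u|_1$ is small,
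\begin{equation}\label{Expansion}
u_{\tau} = Lu + \delta\,d(\theta,-u_y/\eps)\,u_{yy} + E_1 : \nabla^2u + E_0,
\end{equation}
where $|E_1| \leq C(|u|_1 + \eps)$, $|E_0| \leq C(|u|_1^2 + \eps^2)$, and
$$L := \A + k(\theta)\,\partial_y^2 - \frac{y}{2}\,\partial_y + 1.$$

\subsection{The Linearized Equation}
Define even functions $\chi,\,\zeta_0$ and odd functions $\zeta_1,\dots,\zeta_n$ on $\Sp^{n-1}$ by
$$(\A + 1)\chi = k, \qquad (1 - \A)\zeta_0 = k, \qquad \left(\tfrac{1}{2} - \A\right)\zeta_i = k\,\theta_i.$$
For $P = (a,b) \in \R \times \R^n$, the function
$$q_P(\theta,y) := a\left(\chi(\theta) - \frac{y^2}{2}\right) - (b \cdot \theta)\,y$$
is linear in $P$ and solves $Lq_P = 0$. The parameter $a$ measures how quickly the cylinder closes up, and $b$ measures its tilt. The growing modes of $L$ span $\mathcal{U} := \text{span}\{1,\,y,\,\theta_1,\dots,\theta_n\}$.

For continuous functions on $\Sp^{n-1} \times \R$ we use the norm $\|f\| := \sup |f|/(1 + |y|^5)$. We let $S(\tau)f$ be the solution of $v_{\tau} = Lv$ with initial value $f$, which is unique among functions of polynomial growth by the maximum principle.

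\begin{lem}\label{Linear}
There exist a bounded linear map $f \mapsto \Pi f \in \R \times \R^n$ and constants $c,\,C > 0$ such that
\begin{equation}\label{Decay}
\inf_{m \in \mathcal{U}}\|S(\tau)f - q_{\Pi f} - m\| \leq Ce^{-c\tau}\|f\| \quad \text{for all } \tau \geq 0.
\end{equation}
If $f = \sum_{j \leq 4} f_j(\theta)\,y^j/j!$ with $f_j$ smooth, then $\Pi f = (a,b)$ is given by
\begin{equation}\label{PiFormula}
a = -\langle f_2 + \zeta_0f_4\rangle, \qquad b_i = -n\,\langle \theta_if_1 + \zeta_if_3\rangle.
\end{equation}
\end{lem}
\begin{proof}
Assume that $\|f\| = 1$, and let $v = S(\tau)f$. Let $\Theta$ be the diffusion on $\Sp^{n-1}$ with generator $\A$ starting at $\theta$, and let $N$ be an independent standard normal variable. Then
$$v(\theta,y,\tau) = e^{\tau}\,\mathbb{E}\,f\left(\Theta_{\tau},\,e^{-\tau/2}y + \sigma_{\tau}N\right), \qquad \sigma_{\tau}^2 := 2\int_0^{\tau}e^{s-\tau}k(\Theta_s)\,ds.$$
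The variance $\sigma_{\tau}^2$ is bounded above, and it is bounded below when $\tau \geq 1$. Differentiating the Gaussian density, we get
\begin{equation}\label{DerivBounds}
|\partial_y^jv| \leq Ce^{(1-j/2)\tau}\left(1 + e^{-5\tau/2}|y|^5\right)
\end{equation}
for $j \leq 4$ and $\tau \geq 1$, and also for $j = 0$ and $\tau \geq 0$. It thus suffices to treat $\tau \geq 1$. The functions $v_j := \partial_y^jv(\cdot,0,\tau)$ satisfy
\begin{equation}\label{Coefficients}
\partial_{\tau}v_j = (\A + 1 - j/2)\,v_j + k\,v_{j+2}.
\end{equation}
We apply Duhamel's formula on the sphere three times. Since $v_4 = O(e^{-\tau})$, there is a constant $a$ with $v_2 = -a + O(e^{-c\tau})$. Since $v_3 = O(e^{-\tau/2})$, there is a vector $b$ with $v_1 = \langle v_1 \rangle - b\cdot\theta + O(e^{-c\tau})$. Finally,
$$\partial_{\tau}(v_0 - a\chi) = (\A + 1)(v_0 - a\chi) + O(e^{-c\tau}),$$
so $v_0 - a\chi$ is within $O(e^{-c\tau})$ of its projection $m_0$ onto the harmonics of degree at most one. The pair $\Pi f := (a,b)$ is bounded and linear in $f$. Take $m := m_0 + \langle v_1 \rangle y$.

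For $|y| \leq e^{\tau/2}$, the error in the second order Taylor expansion of $v$ at $y = 0$ is at most $Ce^{-\tau/2}|y|^3$. For $|y| \geq e^{\tau/2}$, each of $v$, $m$ and $q_{\Pi f}$ is at most $Ce^{-3\tau/2}|y|^5$ in absolute value, by (\ref{DerivBounds}). This proves (\ref{Decay}).

If $f$ has degree at most four in $y$, then so does $v$. By (\ref{Coefficients}) and the definitions of $\zeta_0$ and $\zeta_i$, the averages $\langle v_2 + \zeta_0v_4 \rangle$ and $\langle \theta_iv_1 + \zeta_iv_3\rangle$ are then independent of $\tau$. Their limits as $\tau \rightarrow \infty$ are $-a$ and $-b_i/n$.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{Proof}
Substituting $u = \eps q_P$ in the second term on the right side of (\ref{Expansion}) gives $\eps\delta F_P$, where
$$F_P(\theta,y) := -a\,d(\theta,\,ay + b\cdot\theta).$$
This leads to the vector field
$$X(P) := \Pi F_P,$$
which depends linearly on $d$. We first show that convex solutions follow $X$, and then we solve for $d$.

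Given $A \geq 1$, we say that a convex body $K$ is \emph{close to} $P$ if its interior contains $\{0\} \times [-\ell,\ell]$, and in $\{|y| \leq \ell\}$ it has the form $|x| \leq \rho(1 + u(x/|x|,y))$ with
$$|u - \eps q_P| < A\eps\delta\,(1 + |y|^5).$$
This condition is open in the Hausdorff distance. Let $P$ range over a compact subset of $\{a > 0\}$, and let $\eps$ be small. Then a body close to $P$ satisfies
\begin{equation}\label{Size}
B_1 \subset K \subset \{|x| \leq \rho + C\eps,\ |y| \leq C/\eps\}.
\end{equation}
Indeed, the radius of $K$ in the direction $\theta$ is a concave function of $y$, and it drops by at least $\eps$ between $y = 0$ and $y = \pm C$.

\begin{lem}\label{Reduction}
Fix $\kappa$, $G$, a compact set $\mathcal{P} \subset \{a > 0\}$, and $\eta > 0$. There exist $A \geq 1$ and $T \geq 5$ such that the following holds for all small $\eps$, with $h := \delta T$. If $K$ is a smooth convex body close to $P \in \mathcal{P}$, then its flow is smooth up to time $1 - e^{-T}$, and
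$$K_{1-e^{-T}} = z + \mu e^{-T/2}K'$$
for some $z \in \R^{n+1}$ and $|\mu - 1| \leq \eps$, where $K'$ is close to a point $P'$ satisfying
$$|P' - P - hX(P)| \leq \eta h.$$
\end{lem}
\begin{proof}
We choose $A$ and $T$ in Step 3. It suffices to show that any sequence of data $(\eps,\Phi,K,P)$ with $\eps \rightarrow 0$ has a subsequence along which the conclusion holds. We suppress the index, assume that $P \rightarrow \bar{P}$, and write $o(1)$ for quantities that tend to zero uniformly along the sequence. Constants $c,\,C,\,C_1,\,C_2$ are independent of $A$ and $T$, while $C_T$ may depend on both.

\smallskip
{\bf Step 1: The flow stays near the cylinder.} For $0 \leq t \leq 1 - e^{-T}$ let
$$w := |x|^2 + W - \rho^2(1-t) + \sqrt{\eps}\,(1+t), \qquad W := 2\rho^2e^{\Lambda t - \ell}\cosh y.$$
At $t = 0$ the set $\{w \leq 0\}$ lies in the interior of $K$. By (\ref{PhiEst}) and homogeneity, the right side of (\ref{LevelSet}) is at most
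$$\rho^2 + C\left(\eps^2 + \min\{1,\,W/|x|\} + W\right).$$
On $\{w = 0\}$ we have $|x|^2 + W \geq e^{-T}$, so this is at most $\rho^2 + C\eps^2 + C_TW$. Since $w_t = \rho^2 + \sqrt{\eps} + \Lambda W$, taking $\Lambda = C_T$ makes $\{w \leq 0\}$ an inner barrier. In particular, the flow is smooth up to time $1 - e^{-T}$. By (\ref{Size}) and (\ref{PhiEst}), the cylinder $\{|x|^2 \leq \rho^2(1-t) + \sqrt{\eps}(1+t)\}$ is an outer barrier.

It follows that the rescaled flow is the graph of a function $u = o(1)$ for $0 \leq \tau \leq T$ and $|y| \leq \ell e^{\tau/2}/2$. By convexity we also have $|\nabla u| = o(1)$ in
$$Q := \{0 \leq \tau \leq T,\ |y| \leq \ell e^{\tau/2}/3\}.$$

\smallskip
{\bf Step 2: The error solves an almost linear equation.} Write $u = \eps q_P + \eps\delta v$. In $Q$ we have $|q_P|_1 + |\nabla^2q_P| \leq C_T\ell^2$ and $\eps\delta|v|_1 = o(1)$, and $\eps\ell^4/\delta = o(1)$. Hence
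$$\frac{|E_1 : \nabla^2q_P|}{\delta} + \frac{|E_0|}{\eps\delta} \leq o(1)(1 + |v|_1), \qquad d(\theta,-u_y/\eps)\,\partial_y^2q_P = F_P + O(\delta|v_y|).$$
Dividing (\ref{Expansion}) by $\eps\delta$ and using $Lq_P = 0$, we obtain
\begin{equation}\label{vEq}
v_{\tau} = Lv + F_P + e_2 : \nabla^2v + e_1\cdot\nabla v + e_0v + e \quad \text{in } Q,
\end{equation}
where $e_2,\,e_1,\,e_0,\,e$ are all $o(1)$.

Since $F_P$ is bounded, for $C_1$ large the function
$$Ae^{-\tau}|y|^5 + (A + C_1)e^{C_1\tau}(1 + y^4) + \frac{2}{\eps\delta}\,e^{C_1\tau - \ell/3}\cosh(e^{-\tau/2}y)$$
is a supersolution of (\ref{vEq}), and its negative is a subsolution. To see this, note that $\partial_{\tau} + \frac{y}{2}\partial_y - 1$ multiplies the first term by $\frac{1}{2}$. The contributions of its derivatives are $O(A(1+y^4))$, and they are absorbed, along with $F_P + e$, by the second term. The third term is a supersolution of the homogeneous equation, because $\partial_{\tau} + \frac{y}{2}\partial_y$ annihilates functions of $e^{-\tau/2}y$.

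This barrier exceeds $|v|$ on the parabolic boundary of $Q$. As $e^{-\ell/6}/(\eps\delta) \rightarrow 0$, the maximum principle gives
\begin{equation}\label{vBound}
|v| \leq Ae^{-\tau}|y|^5 + (A + C_1)e^{C_1\tau}(1 + y^4) + o(1) \quad \text{for } |y| \leq \ell e^{\tau/2}/6.
\end{equation}
When $\tau = T \geq 5$, this range includes $|y| \leq 2\ell$.

\smallskip
{\bf Step 3: Passing to the limit.} By (\ref{vBound}) and the Krylov-Safonov interior H\"{o}lder estimate \cite{L}, a subsequence of the functions $v$ converges locally uniformly in $\{0 < \tau \leq T\}$. The limit $\bar{v}$ is a viscosity solution, hence a classical solution, of $\bar{v}_{\tau} = L\bar{v} + F_{\bar{P}}$. It has polynomial growth, and $\|\bar{v}(1)\| \leq CA$. Therefore
$$\bar{v}(T) = S(T-1)\bar{v}(1) + \int_0^{T-1}S(s)F_{\bar{P}}\,ds.$$
Let $Y := \Pi\bar{v}(1) + (T-1)X(\bar{P})$. By Lemma \ref{Linear} there exists $m \in \mathcal{U}$ such that
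$$\|\bar{v}(T) - q_Y - m\| \leq CAe^{-cT} + C_2, \qquad |Y - TX(\bar{P})| \leq CA.$$
We choose $A := 8C_2 + 1$. We then choose $T$ so large that the first bound is at most $A/4$ and the second is at most $\eta T/2$.

We claim that, for small $\eps$ in the subsequence,
\begin{equation}\label{Improved}
|v(T) - q_Y - m| \leq \frac{A}{2}\,(1 + |y|^5) \quad \text{for } |y| \leq 2\ell.
\end{equation}
For $|y|$ larger than a constant independent of $\eps$ this follows from (\ref{vBound}), since $e^{-T} < 1/4$. For the remaining $y$ it follows from the uniform convergence to $\bar{v}$.

\smallskip
{\bf Step 4: Recentering.} Write $m = m_0 + m_1y + m_2\cdot\theta$, and let
$$y_0 := \delta m_1/a, \qquad x_0 := \rho\eps(\delta m_2 - y_0b), \qquad \mu := 1 + \eps\delta m_0,$$
$$K' := \mu^{-1}\left(e^{T/2}K_{1-e^{-T}} - (x_0,y_0)\right).$$
By (\ref{Improved}), in $\{|y| \leq 2\ell\}$ the boundary of $e^{T/2}K_{1-e^{-T}}$ lies between the graphs of
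$$u^{\pm} := \eps q_P + \eps\delta\left(q_Y + m \pm \frac{A}{2}(1 + |y|^5)\right),$$
and $|u^{\pm}|_1 \leq C_T\eps\ell^5$. The homothety that defines $K'$ maps these graphs to the graphs of
$$u^{\pm}(\theta,\,y + y_0) - \eps\delta m_0 - \rho^{-1}x_0\cdot\theta + o(\eps\delta).$$
We have $q_P(\theta,y + y_0) = q_P(\theta,y) - y_0(ay + b\cdot\theta) + O(\delta^2)$, so $m$ cancels. The new graphs are thus given by
$$\eps q_{P + \delta Y} \pm \eps\delta\left(\frac{A}{2} + o(1)\right)(1 + |y|^5).$$
We conclude that $K'$ is close to $P' := P + \delta Y$, which satisfies the desired estimate because $X$ is continuous.
\end{proof}

The next lemma provides the freedom that we need in order to prescribe $X$.

\begin{lem}\label{Independence}
There exist even functions $\kappa$, arbitrarily small in $C^3$, such that the $n^2 + 1$ functions
$$\zeta_0 - 1, \qquad (\zeta_i - \theta_i)\,\theta_j \quad (1 \leq i,\,j \leq n)$$
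are linearly independent and orthogonal in $L^2(\Sp^{n-1})$ to all polynomials of degree at most four.
\end{lem}
\begin{proof}
The linear combination of these functions with coefficients $(c,B) \in \R \times \R^{n\times n}$ is
$$T_{c,B}\,\kappa := c\,(1-\A)^{-1}\kappa + \sum_{i,j}B_{ij}\,\theta_j\left(\tfrac{1}{2} - \A\right)^{-1}(\theta_i\kappa).$$
We claim that if $T_{c,B}$ vanishes on the spherical harmonics of all large even degrees, then $(c,B) = 0$.

Let $Y \neq 0$ be a harmonic polynomial that is homogeneous of degree $N$, and set
$$\lambda_N := \rho^{-2}N(N+n-2), \quad \mu_0 := (1 + \lambda_N)^{-1}, \quad \mu_{\pm} := \left(\tfrac{1}{2} + \lambda_{N\pm 1}\right)^{-1}.$$
The function $\theta_iY$ is a sum of harmonics of degrees $N \pm 1$, and the one of degree $N-1$ is $\partial_iY/(2N+n-2)$. Thus
\begin{equation}\label{TY}
T_{c,B}Y = c\mu_0Y + \mu_+(\theta\cdot B\theta)\,Y + \frac{\mu_- - \mu_+}{2N+n-2}\,(B\theta)\cdot DY.
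\end{equation}
If this vanishes, then $|x|^2$ divides $(x\cdot Bx)\,Y(x)$. The polynomial $|x|^2$ is irreducible over $\R$ and does not divide $Y$, so $B = c_1I + \Omega$ with $\Omega$ antisymmetric. The right side of (\ref{TY}) is then the sum of $(c\mu_0 + c_1\mu_1)Y$ and a nonzero multiple of $(\Omega\theta)\cdot DY$, where
$$\mu_1 := (1-\omega)\mu_+ + \omega\mu_-, \qquad \omega := \frac{N}{2N+n-2}.$$
The map $Y \mapsto (\Omega\theta)\cdot DY$ is skew-adjoint on the harmonics of degree $N$, and it vanishes only if $\Omega = 0$. Hence $\Omega = 0$, and $c\mu_0 + c_1\mu_1 = 0$ for all large even $N$. One checks that $(1-\omega)\lambda_{N+1} + \omega\lambda_{N-1} = \lambda_N + \frac{1}{2}$, so $\mu_1 > \mu_0$ by the strict convexity of $1/t$. On the other hand, $\mu_1/\mu_0 \rightarrow 1$ as $N \rightarrow \infty$. It follows that $c = c_1 = 0$, proving the claim.

By the claim we can choose harmonics $Y_1,\,Y_2,\dots$ of even degrees $N_1 \geq 8$ and $N_{l+1} \geq N_l + 6$, so that the dimension of $\{(c,B) : T_{c,B}Y_1 = \dots = T_{c,B}Y_l = 0\}$ drops at each step until it is zero. By (\ref{TY}), the function $T_{c,B}Y_l$ involves only the degrees $N_l - 2$, $N_l$ and $N_l + 2$. Any small nonzero multiple of $\sum_l Y_l$ thus has the required properties.
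\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Take $\kappa$ from Lemma \ref{Independence}. We first ignore the requirement that $G$ have compact support, and look for it in the form
$$G_0 = \frac{s^4}{24} + \psi(\theta)\,\frac{s^6}{720}, \qquad \text{so that} \qquad d_0 = \frac{s^2}{2} + \psi(\theta)\,\frac{s^4}{24}.$$
Here $\psi$ is the constant $2n(n+2)$ plus a linear combination of the functions in Lemma \ref{Independence}, so it is even. The Taylor coefficients of $-a\,d_0(\theta,ay + b\cdot\theta)$ in $y$ are $f_j = -a^{j+1}\partial_s^jd_0(\theta,b\cdot\theta)$. We also have
$$\langle \theta\,(b\cdot\theta)\rangle = \frac{b}{n}, \qquad \langle \theta\,(b\cdot\theta)^3\rangle = \frac{3|b|^2b}{n(n+2)}.$$
By (\ref{PiFormula}), the corresponding vector field is
$$X_0(a,b) = \Bigl(a^3\left(1 + (n+2)|b|^2 + z_0a^2\right),\ \ a^2\left(1 + n|b|^2\right)b + a^4Zb\Bigr),$$
where $z_0 := \langle \psi\zeta_0\rangle$ and $Z_{ij} := n\langle\psi\zeta_i\theta_j\rangle$. By linear independence, we can choose $\psi$ to give $z_0$ and $Z$ any values that we like.

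Write $b = (r\cos\phi,\,r\sin\phi,\,b'')$, where $b''$ is absent if $n = 2$. We take $z_0 = -(n+3)$. We take $Z = -(n+1)I + J$ in the first two coordinates, where $J$ is the rotation by $\pi/2$, and $Z = -(n+2)I$ in the others. The flow of $X_0$ is then
\begin{align*}
\dot{a} &= a^3\left(1 + (n+2)|b|^2 - (n+3)a^2\right), & \dot{\phi} &= a^4, \\
\dot{r} &= a^2\left(1 + n|b|^2 - (n+1)a^2\right)r, & \dot{b}'' &= a^2\left(1 + n|b|^2 - (n+2)a^2\right)b''.
\end{align*}
The circle $\{a = r = 1,\ b'' = 0\}$ is a periodic orbit. The linearization at this circle has eigenvalues $-2$ and $-4$ in the variables $(a,r)$, and $-1$ in the variables $b''$. Hence there is a positive definite quadratic form $\mathcal{V}$ in $(a-1,\,r-1,\,b'')$ such that $X_0\cdot D\mathcal{V} \leq -c\mathcal{V}$ near the circle.

Let $\mathcal{P} := \{\mathcal{V} \leq c_0\}$, with $c_0 > 0$ so small that this inequality holds in $\mathcal{P}$ and $|a-1|,\,|r-1| \leq 1/100$ there. If $P \in \mathcal{P}$ and $|P' - P - hX_0(P)| \leq 2\eta h$, then
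$$\mathcal{V}(P') \leq (1 - ch)\mathcal{V}(P) + C(\eta h + h^2).$$
We can therefore fix $\eta > 0$ such that, for all small $h$, every such $P'$ satisfies
\begin{equation}\label{Trapping}
P' \in \mathcal{P}, \qquad h/2 \leq \phi(P') - \phi(P) \leq 2h.
\end{equation}

Now let $G(\theta,s) := \gamma(s/s_0)\,G_0(\theta,s)$, where $\gamma \in C^{\infty}_c(\R)$ is even and equals $1$ on $[-1,1]$. Then $d - d_0$ vanishes for $|s| \leq s_0$, and it is bounded by $Cs^4$ uniformly in $s_0 \geq 1$. Since the norm $\|\cdot\|$ has a weight of degree five, we get $|X - X_0| \leq C/s_0$ in $\mathcal{P}$. We fix $s_0$ so that $|X - X_0| \leq \eta$ in $\mathcal{P}$. We then take $A$ and $T$ from Lemma \ref{Reduction}, and finally we take $\eps$ small. This determines $\Phi_{\eps}$ and its $C^2$ neighborhood.

Our set of initial data consists of the bodies that are close to a fixed $P_0 = (a,b) \in \mathcal{P}$. To see that it is nonempty, let $\mathcal{N}$ be the norm on $\R^n$ with unit ball $\{|x| \leq \rho(1 + \eps a\chi)\}$. The convex body $\{\mathcal{N}(x + \eps\rho\,by) + \eps ay^2/2 \leq 1\}$ has $u = \eps q_{P_0} + O(\eps^2\ell^4)$, so it is close to $P_0$.

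Let $K$ be any smooth body in this set. By Lemma \ref{Reduction}, (\ref{Trapping}) and induction, there are times $t_j$ such that
$$K_{t_j} = z_j + r_jK^j, \qquad t_{j+1} - t_j = r_j^2(1 - e^{-T}), \qquad \left|e^{T/2}r_{j+1}/r_j - 1\right| \leq \eps,$$
where $K^j$ is close to $P_j \in \mathcal{P}$ and consecutive points $P_j$ satisfy (\ref{Trapping}). Thus $t_j$ increases to a finite time $t_*$, and $t_* - t_j$ is comparable to $r_j^2$. The bodies $K_t$ are nested, so (\ref{Size}) shows that they shrink to a point and satisfy (1).

It remains to detect the rotation by a quantity that is invariant under homotheties. For a convex body $K$ with nonempty interior, let $w_K(\xi,p)$ be the oscillation of $\xi\cdot x + py$ over $K$, and let
$$I_i(K) := \frac{1}{2\eps}\log\frac{w_K(e_i,-\eps\rho)}{w_K(e_i,\eps\rho)}, \qquad i = 1,\,2.$$
The map $I = (I_1,I_2)$ is continuous in the Hausdorff distance and invariant under homotheties. Suppose that $K$ is close to $P \in \mathcal{P}$, and let $s = \pm 1$. Then
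\begin{align*}
\max_K\,(\theta\cdot x + \eps\rho sy) &= \rho + \eps\rho\max_y\,\left(q_P(\theta,y) + sy\right) + o(\eps) \\
&= \rho + \eps\rho\left(a\chi(\theta) + \frac{(s - b\cdot\theta)^2}{2a}\right) + o(\eps).
\end{align*}
Indeed, for $C$ large the maximum over $K \cap \{|y| \leq C\}$ has this expansion and is attained where $|y| < C$, so by convexity it is the maximum over $K$. It follows that $I_i(K) = b_i/a + o(1)$ as $\eps \rightarrow 0$, uniformly in $K$ and $P$.

Let $N := \lfloor 1/h \rfloor$. By (\ref{Trapping}), the angle $\phi$ increases by an amount between $1/3$ and $2$ in any $N$ steps. For $\eps$ small we conclude that
$$|I(K_{t_{j+N}}) - I(K_{t_j})| \geq 1/4 \quad \text{for all } j.$$
This proves (2). Given a blow-up along $\lambda_i \rightarrow 0$, choose $j = j(i)$ with $r_j$ comparable to $\lambda_i$. The times $\lambda_i^{-2}(t_j - t_*)$ and $\lambda_i^{-2}(t_{j+N} - t_*)$ stay in a compact subset of $(-\infty,0)$. Along a subsequence they converge to two times at which the slices of the blow-up have different values of $I$. This proves (3).
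\end{proof}

\begin{rem}\label{Monotonicity}
For these integrands there is no continuous, homothety-invariant functional on convex bodies that is monotone along the flow and is constant only on self-similar solutions. Indeed, by (1) the rescaled bodies lie in a compact family. Such a functional would thus converge as $t \rightarrow t_*$, and it would be constant on every blow-up, contradicting (3).
\end{rem}

\begin{rem}\label{Gradient}
The term $\kappa$ in (\ref{PhiDef}) is essential to the argument. If $\kappa = 0$, then $L$ is self-adjoint with respect to a Gaussian weight, and integration by parts gives
$$X = \left(\tfrac{1}{2}a^2\,\partial_a\mathcal{Z},\ na^2\,D_b\mathcal{Z}\right), \qquad \mathcal{Z}(a,b) := \mathbb{E}\,\bigl\langle d(\theta,\,\sqrt{2}\,aN + b\cdot\theta)\bigr\rangle,$$
with $N$ standard normal. This field is gradient-like for every $G$. We also note that $\Phi_{\eps}$ is not close to $1$ in $C^3$. We do not know whether Huisken's theorem holds for integrands that are.
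\end{rem}

\section{Proof of Theorem \ref{Dumbbell}}\label{ProofDumbbell}
We consider Wulff shapes and hypersurfaces that are invariant under rotations about the $y$ axis and under reflection in $\{y = 0\}$. We describe them by profile curves in the $(r,y)$ plane, where $r = |x|$. Let $w(\sigma) = (z(\sigma),\,\hat{y}(\sigma))$ be the profile of the Wulff shape, parametrized counterclockwise by arclength with $w(0)$ on the positive $r$ axis. Let $\nu(\sigma) = (\nu_r,\nu_y)$ be its outer normal. Then $\Phi(\nu) = w\cdot\nu$ and $D\Phi(\nu) = w$.

Suppose that the profile $\Gamma(s) = (r(s),y(s))$ of $\Sigma$ has unit tangent $w'(\sigma(s))$. The differential of the map $D\Phi(\nu)$ on $\Sigma$ has the eigenvalue $\sigma'$ along the profile, and the eigenvalue $z/r$ along the parallels. Hence $\sqrt{-t}\,\Sigma$ solves (\ref{Flow}) with $M = \Phi$ if and only if
\begin{equation}\label{ODE}
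\Gamma' = w'(\sigma), \qquad \sigma' = H - (n-1)\frac{z}{r}, \qquad H := \frac{\Gamma\cdot\nu}{2\,w\cdot\nu},
\end{equation}
and in this case $H_{\Phi} = H$. We impose $\Gamma(0) = (r_0,0)$ and $\sigma(0) = 0$, so that the solution extends smoothly by reflection.

\begin{proof}[{\bf Proof of Theorem \ref{Dumbbell}}]
{\bf Step 1: A polygonal solution.} Let $\Gamma$ run from $(r_0,0)$ to $(r_1,\,r_1 - r_0)$ along the line $r - y = r_0$, and then toward the axis along the line $r + y = 2r_1 - r_0$. On a straight piece of $\Gamma$ the point $w$ moves parallel to $\Gamma$. Thus $H$ is constant there, and (\ref{ODE}) becomes the linear equation
\begin{equation}\label{LinearODE}
\frac{d}{dr}\left(r^{n-1}z\right) = Hr^{n-1}.
\end{equation}
We ask that $w = (1,0)$ at both corners of $\Gamma$. This puts $w$ on the profile $\{|z| + |\hat{y}| = 1\}$ of a double cone, with $\sigma < 0$ on the first piece and $\sigma > 0$ on the second.

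On the first piece $H = H_0 := r_0/2$. The solution of (\ref{LinearODE}) with $z(r_0) = 1$ returns to the value $1$ at $r_1 = \lambda r_0$, where $\lambda > 1$, provided that
\begin{equation}\label{r0}
r_0^2 = 2n\,\frac{\lambda^{n-1} - 1}{\lambda^n - 1}.
\end{equation}
We use $\lambda$ as a parameter and define $r_0$ by (\ref{r0}). Then $r_0^2 < 2(n-1)$, and
$$z = r_0^{n-1}\left(1 - \frac{r_0^2}{2n}\right)r^{1-n} + \frac{r_0}{2n}\,r$$
is positive and strictly convex in $r$. In particular $z < 1$ on $(r_0,r_1)$, and
\begin{equation}\label{Corners}
H_0 - \frac{n-1}{r_0} < 0 < H_0 - \frac{n-1}{r_1},
\end{equation}
since these two numbers are the values of $dz/dr$ at the endpoints.

On the second piece $H = H_1 := r_1 - r_0/2$, and
\begin{equation}\label{Ratio}
\frac{z}{r} = \frac{H_1}{n} + \left(\frac{1}{r_1} - \frac{H_1}{n}\right)\left(\frac{r_1}{r}\right)^n.
\end{equation}
By (\ref{r0}) we have
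$$\frac{H_1r_1}{n} = (2\lambda - 1)\left(1 - \frac{1}{1 + \lambda + \dots + \lambda^{n-1}}\right),$$
which increases strictly from $\frac{n-1}{n}$ to $\infty$. Let $\lambda_*$ be the value at which it equals $1$, let $r_*$ be the corresponding value of $r_1$, and let $m_* := 1/r_*$. For $\lambda = \lambda_*$ we have $z/r = m_* = H_1/n$ on the second piece, so $\Gamma$ and $w$ reach the axis together.

\smallskip
{\bf Step 2: Smoothing.} Take a sequence of smooth, uniformly convex Wulff shapes with the stated symmetries that converges to the double cone. Their profiles converge uniformly, and by convexity their tangents converge locally uniformly away from the vertices. Below, $o(1)$ refers to this sequence. We solve (\ref{ODE}) for each of these Wulff shapes, with $r_0$ given by (\ref{r0}) and $\lambda$ in a small interval about $\lambda_*$.

We claim that the solutions converge to the polygonal ones, uniformly in $\lambda$, up to any point of the second piece before which $r > 0$ and $0 < z < 1$. The right side of (\ref{ODE}) is bounded while $r$ is bounded below, and it converges where $w$ is away from the vertices. So we only need to examine the passage through $\sigma = 0$. For $\sigma$ near $0$, the point $w$ is near $(1,0)$ and $|\nu_y/\nu_r| \leq 1 + o(1)$, so $H$ is close to $\frac{1}{2}(r + y\nu_y/\nu_r)$. This quantity is close to $H_0$ near the first corner of $\Gamma$, and close to the interval $[H_0,H_1]$ near the second. By (\ref{Corners}), we have $\sigma' \leq -c$ near the first corner and $\sigma' \geq c$ near the second, for some $c > 0$ independent of the Wulff shape. Hence every limit of solutions leaves $\sigma = 0$ at once and in the stated direction, which proves the claim. We have also shown that $H \geq H_0 - o(1)$ on this part of the solution.

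\smallskip
{\bf Step 3: Closing up.} Let $m := z/r$ and $\mu := m_*/2$. Choose $\lambda_- < \lambda_* < \lambda_+$ so that, for all $\lambda \in [\lambda_-,\lambda_+]$, we have $|H_1/n - m_*| < \mu/2$, and the value of (\ref{Ratio}) at $r = r_*/2$ is within $\mu/2$ of $m_*$. We follow the smooth solutions from the point on the second piece where $r = r_*/2$, for as long as
\begin{equation}\label{Region}
r > 0, \qquad |m - m_*| \leq \mu.
\end{equation}
In this region $\sigma > 0$ and $z \leq 3/4$. Thus $r$ is decreasing and $|dy/dr| \leq 2$, and (\ref{ODE}) gives
\begin{equation}\label{mEq}
r\,\frac{dm}{dr} = H - nm.
\end{equation}

We have $H = H_1 + o(1)$ uniformly in the region (\ref{Region}). To see this, fix $\bar{r} > 0$ small. While $r \geq \bar{r}$, the point $w$ stays away from the vertices, so $\Gamma$ stays within $o(1)$ of the line $r + y = 2H_1$ and $H = H_1 + o(1)$. Once $r \leq \bar{r}$, the points $\Gamma$ and $w$ are within $C\bar{r} + o(1)$ of $(0,2H_1)$ and $(0,1)$ respectively, and $\nu_y \geq 1/2$. Hence $|H - H_1| \leq C\bar{r} + o(1)$, and $\bar{r}$ was arbitrary.

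We now fix a Wulff shape far along the sequence, so that $|H/n - m_*| < \mu$ in the region (\ref{Region}). By (\ref{mEq}), a solution that reaches $m = m_* \pm \mu$ crosses this value transversally, and leaves the region as $r$ decreases. The set of $\lambda$ for which it leaves through $m_* + \mu$, and the set for which it leaves through $m_* - \mu$, are therefore disjoint and relatively open in $[\lambda_-,\lambda_+]$. By (\ref{Ratio}) and Step 2, we may assume that the first contains $\lambda_-$ and the second contains $\lambda_+$. Hence some $\lambda$ belongs to neither.

For this $\lambda$ the solution satisfies (\ref{Region}) all the way to the axis. Then $z = O(r)$, so $\Gamma$ meets the axis orthogonally. Both $z/r$ and $\sigma' = H - (n-1)m$ are bounded, so the principal curvatures are bounded. Near each pole the hypersurface $\Sigma$ generated by $\Gamma$ and its reflection is thus a $C^{1,1}$ graph. It solves a uniformly elliptic quasilinear equation with smooth coefficients, so it is smooth.

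The coordinate $y$ increases strictly along $\Gamma$, so $\Sigma$ is an embedded sphere. We have $H_{\Phi} = H > 0$ everywhere on $\Sigma$. Finally, $\sigma'(0) < 0$ by (\ref{Corners}), so the curvature of the profile is negative at $y = 0$.
\end{proof}

\begin{rem}
When $n = 2$ the polygonal dumbbell is given by $\lambda_* = \frac{1+\sqrt{3}}{2}$ and $r_0^2 = \frac{8}{3+\sqrt{3}}$. In contrast with Theorem \ref{Main}, the integrands in Theorem \ref{Dumbbell} are far from the area integrand. They are smoothings of $\max\{|\xi|,\,|p|\}$.
\end{rem}

\end{document}
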